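\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\C{\mathbb C}
\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cS{\mathcal S}\def\cU{\mathcal U}
\def\cQ{\mathcal Q}\def\cF{\mathcal F}\def\cJ{\mathcal J}\def\cB{\mathcal B}
\def\red{\mathrm{red}}\def\pr{\mathrm{pr}}\def\Prob{\mathrm{Prob}}
\def\Reg{\mathrm{Reg}}\def\Cut{\mathrm{Cut}}\def\supp{\operatorname{supp}}
\def\ho{\mathbin{\hat\otimes}}

\begin{document}
\title{The Baum--Connes conjecture with coefficients\\ for relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

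This article proves that a relatively hyperbolic group satisfies the Baum--Connes conjecture with coefficients if and only if its peripheral subgroups do. This follows from a theorem on products of hyperbolic graphs, in which the graphs need not be locally finite and the action need not be proper.

Groups are second countable, coefficient algebras are separable, and graphs are countable and simplicial. A locally compact group $G$ satisfies the conjecture with coefficients \cite{BCH}, abbreviated BCC, if the assembly map
\[\mu^{G,A}_{\red}:K_*^{\mathrm{top}}(G,A)\to K_*(A\rtimes_rG)\]
is bijective for all $G$-$C^*$-algebras $A$. Groups with the Haagerup property satisfy BCC \cite{HK}, but some discrete groups do not \cite{HLS}.

Lafforgue \cite{L12} proved BCC for groups acting properly on a hyperbolic, weakly geodesic, uniformly locally finite space, injectivity being due to Kasparov and Skandalis \cite{KS}. For actions on trees, Oyono-Oyono \cite{Oy} showed, using Pimsner's exact sequence, that BCC passes from the stabilizers to the group. For relatively hyperbolic groups the closest result is that of Nishikawa and Petrosyan \cite{NP}. They use Dehn filling to reduce to Lafforgue's theorem. For this they assume that each peripheral subgroup $P$ is residually finite and satisfies BCC \emph{with finite wreath products}, meaning that $P\wr\Phi$ satisfies BCC for all finite groups $\Phi$. Residual finiteness is also assumed in the analogous result \cite{WWZZ} on the $\tau$-Baum--Connes conjecture. Lajoinie-Dodel \cite{LD2} obtained the conjecture without coefficients for a class of peripheral subgroups that includes CAT(0) groups with property (RD). For the Farrell--Jones conjecture, the passage from the peripheral subgroups to the group is a theorem of Bartels \cite{Ba}.

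Two definitions are needed for the statement.

\begin{defi}
A connected graph with path metric $d$ is \emph{hyperbolic} if there is $\delta\in\N$ such that, for all vertices $a,b,y,z$,
\[d(a,b)+d(y,z)\le\max\big(d(a,y)+d(b,z),\,d(a,z)+d(b,y)\big)+\delta .\]
It is \emph{uniformly fine} if, for each $n$, the number of circuits of length at most $n$ through an edge is bounded independently of the edge.
\end{defi}

All trees are uniformly fine and hyperbolic. So are hyperbolic graphs of bounded degree and coned-off Cayley graphs of relatively hyperbolic groups.

\begin{defi}
An \emph{action} of $G$ on a product $X_1\times\dots\times X_m$ of connected graphs is an action on the graph $X_1\sqcup\dots\sqcup X_m$ with open vertex stabilizers. The factors may be permuted.
\end{defi}

\begin{thm}\label{main}
Let a locally compact group $G$ act on a product $X_1\times\dots\times X_m$ of uniformly fine hyperbolic graphs. Let $\cF$ be the set of open subgroups that have a finite orbit in the product, and let $A$ be a $G$-$C^*$-algebra. If $\mu_{\red}^{H,A}$ is bijective for every $H\in\cF$, then $\mu_{\red}^{G,A}$ is bijective.
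\end{thm}

\begin{cor}\label{rel}
Let $G$ be a countable group hyperbolic relative to $P_1,\dots,P_k$. Then $G$ satisfies BCC if and only if every $P_i$ does. The same is true of BCC with finite wreath products.
\end{cor}

\begin{cor}\label{prod}
A locally compact group acting properly on a finite product of hyperbolic graphs of bounded degree satisfies BCC with finite wreath products.
\end{cor}

Corollary \ref{rel} allows, for instance, any peripheral subgroups with the Haagerup property, residually finite or not. By \cite[\S1]{L12}, the spaces in Lafforgue's theorem can be replaced by hyperbolic graphs of bounded degree, so that theorem is contained in the case $m=1$ of Corollary \ref{prod}. The case of several factors was asked for in the introduction of \cite{NP}. Lafforgue also asked about spaces of bounded coarse geometry. That case is not treated here, and nothing is claimed about connected groups such as $Sp(n,1)$.

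The strategy comes from \cite{L12}, where it is traced to Julg and Higson. One deforms the permutation representation on an acyclic simplicial complex through non-unitary representations of slow growth. For relatively hyperbolic groups, representations of slow growth were first constructed in \cite{LD1}. Our deformation differs from Lafforgue's, and we use neither his theorem nor a $\gamma$ element.

First, we replace the Rips complex by the set of finite maxima of distance functions. This is a tropical convex hull \cite{DS}, akin to the injective hulls studied by Lang \cite{La} and the lattices used by Haettel \cite{Ha}. It retracts canonically onto its balls, and the retractions towards different origins merge \emph{exactly} after a bounded time. The formulas of Pytlik and Szwarc \cite{PS} for trees then give bounded operators on ordinary $\ell^2$ spaces. Second, a differential equation makes the deformation constant modulo compact operators. Third, an auxiliary real variable localizes the unitary end of the deformation over a finite-dimensional space with stabilizers in $\cF$. The last two steps use the nested sets of \cite{KS}, an averaged distance in the spirit of \cite{MY,L12}, and the device of stopping a geodesic at its first large angle (compare \cite{Ba,CD,Oz}).

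\section{Structure of the proof}

In this section we reduce everything to Theorem \ref{homot}, which concerns a single graph and no coefficients. The first reduction is to a vanishing statement.

\begin{thm}\label{vanish}
In the setting of Theorem \ref{main}, if $K_*(A\rtimes_rH)=0$ for all $H\in\cF$, then $K_*(A\rtimes_rG)=0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} and its corollaries, assuming Theorem \ref{vanish}]
By Meyer and Nest \cite[\S\S5, 10]{MN}, there is a $G$-$C^*$-algebra $\mathcal N$, the cone of the Dirac morphism, with the following property. For each closed subgroup $H$, the map $\mu^{H,A}_{\red}$ is bijective if and only if $K_*((\mathcal N\otimes A)\rtimes_rH)=0$. Theorem \ref{main} is therefore Theorem \ref{vanish} for $\mathcal N\otimes A$.

In Corollary \ref{prod} the members of $\cF$ are compact, and the hypothesis passes to finite wreath products.

In Corollary \ref{rel}, $G$ acts on a fine hyperbolic graph $X$ with finitely many orbits of edges, finite edge stabilizers, and vertex stabilizers that are finite or conjugate to some $P_i$ \cite{Bo}. Such a graph is uniformly fine. Two vertices are joined by finitely many geodesics, so a member of $\cF$ is finite or fixes a vertex. As BCC passes to subgroups \cite{CE}, the first assertion follows. For the second, let $G\wr\Phi$ act on $X^\Phi$. A member of $\cF$ is now virtually contained in a product of vertex stabilizers. BCC with finite wreath products passes to subgroups, finite products and overgroups of finite index \cite[\S4]{NP}, so the theorem applies again.
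\end{proof}

Give the product the maximum metric and fix a point $x$ in it. For a $C^*$-algebra $E$ put $E_\infty=\ell^\infty(\N,E)/c_0(\N,E)$. Let $\cS$ be $C_0(\R)$, graded by parity. We use the comultiplication $\nabla:\cS\to\cS^{\ho m}$, $\psi\mapsto\psi(t_1+\dots+t_m)$, of \cite{HG}. Its image is fixed by the graded permutations of the factors, and it preserves evaluation at $0$.

\begin{defi}
A representation $\pi$ of $G$ by even operators on a separable graded Hilbert space $\cH$ is \emph{moderate} if it is $*$-strongly continuous and $\|\pi(g)\|$ is bounded by a polynomial in $d(x,gx)$. A \emph{cycle} is a moderate representation $\pi$ together with a graded $*$-homomorphism $\Theta:\cS\to\cK(\cH)_\infty$ such that, for each $\psi$,
\[\|[\pi(g),\Theta(\psi)_n]\|\to0\quad\text{uniformly on compact subsets of }G .\]
It is \emph{trivial} if $\Theta(\psi)_n=\psi(0)q$, where $q$ is the orthogonal projection onto an even invariant unit vector.

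A \emph{homotopy} consists of moderate representations $\pi_t$, norm continuous in $t\in[0,1]$ uniformly on compact subsets of $G$, and a graded $*$-homomorphism $\cS\to C([0,1],\cK(\cH))_\infty$ satisfying the condition above uniformly in $t$. Cycles joined by a finite chain of homotopies are \emph{homotopic}.
\end{defi}

\begin{defi}
Let $W$ be a countable $G$-set with open stabilizers. Let $\Prob_N(W)$ be the set of probability measures on $W$ with at most $N$ atoms. A \emph{position} on $\cH$ is an orthogonal decomposition $\cH=\bigoplus_\mu1_\mu\cH$ into graded infinite-dimensional subspaces, indexed by a countable subset of $\Prob_N(W)$. An operator $Z$ is \emph{$(g,\varepsilon)$-controlled} if $1_\mu Z1_{\mu'}=0$ whenever $\|\mu-g\mu'\|_1>\varepsilon$.

A cycle $(\pi,\Theta)$ is \emph{controlled over $W$} if $\pi$ is unitary and there is a sequence of positions, with $N$ fixed, such that, as $n\to\infty$:
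\begin{itemize}
\item $\pi(g)$ is $(g,o(1))$-controlled, uniformly on compact subsets of $G$;
\item each $\Theta(\psi)$ is a limit in $\cK(\cH)_\infty$ of bounded sequences of $(1,o(1))$-controlled compact operators.
\end{itemize}
\end{defi}

\begin{thm}\label{homot}
Let $G$ act on a uniformly fine hyperbolic graph $X$. There is a countable $G$-set $T$ with open stabilizers, mapping equivariantly to the set of nonempty finite subsets of $X$, such that some trivial cycle is homotopic to a cycle controlled over $T$.
\end{thm}

Two lemmas lead from here to Theorem \ref{vanish}. Put $B=A\rtimes_rG$. For $\pi$ moderate and $b\in C_c(G,A)$, put $\Pi(b)=\int\pi(g)\otimes b(g)u_g\,dg$. The first lemma is a form of Higson's argument in \cite{L10}.

\begin{lem}\label{higson}
$\Pi(b)$ is a bounded multiplier of $\cK(\cH)\otimes B^+$, with spectral radius at most $\|b\|_B$.
\end{lem}

\begin{proof}[Proof, assuming Lemma \ref{colour}]
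The first assertion follows from $*$-strong continuity. Suppose that $d(x,gx)\le R$ on $\supp b$, with $R\ge1$. In a faithful regular representation,
\[(\Pi(b)\xi)(s)=\int\big(\pi(g)\otimes s^{-1}(b(g))\big)\xi(g^{-1}s)\,dg .\]
This operator moves the point $s^{-1}x$ by at most $R$. Let $\Omega\subset G$ be the preimage under $s\mapsto s^{-1}x$ of a set of diameter $O(R)$, and let $s_0\in\Omega$. Then $\Pi(b)1_\Omega=V(1\otimes b)V^{-1}1_\Omega$, where $V$ is multiplication by $\pi(ss_0^{-1})$. Its norm is thus at most $\|b\|$ times a polynomial in $R$.

By Lemma \ref{colour}, applied to each factor, the product splits into $O(R^m)$ classes, each a union of sets of diameter $O(R)$ at mutual distance more than $2R$. Within a class, the operators $\Pi(b)1_\Omega$ have orthogonal domains and orthogonal ranges. So $\|\Pi(b)\|$ is at most $\|b\|$ times a polynomial in $R$. Apply this to the powers of $b$.
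\end{proof}

The second lemma is a controlled Mayer--Vietoris argument, in the spirit of \cite{GWY}. Fix a sequence of positions over $W$, and put $\cB=\cK(\cH)\otimes B$. Let $\cQ\subset\cB_\infty$ be the closure of the set of bounded sequences $Z_n\in C_c(G,\cK(\cH)\otimes A)$ such that $Z_n(g)$ is $(g,\varepsilon_n)$-controlled for all $g$, with $\varepsilon_n\to0$. It is a $C^*$-algebra.

\begin{lem}\label{MV}
Suppose that $K_*(A\rtimes_rH)=0$ for every open subgroup $H$ with a finite orbit in $W$. Then the map $K_0(\cQ)\to K_0(\cB_\infty)$ is zero.
\end{lem}

\begin{proof}
Let $\mu_{(1)}\ge\mu_{(2)}\ge\cdots$ be the masses of $\mu\in\Prob_N(W)$. For $1\le j\le N$ put $\varphi_j(\mu)=j(\mu_{(j)}-\mu_{(j+1)})$. These functions are invariant and Lipschitz, and their sum is $1$. Where $\varphi_j>0$, let $w_j(\mu)$ be the set of the $j$ heaviest atoms. If $\varphi_j(\mu)\ge c$ and $\|\mu-\mu'\|_1<c/N$, then $w_j(\mu')=w_j(\mu)$.

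Through the positions, the $\varphi_j$ act as multipliers of $\cQ$. They are central. Indeed, cut $[0,1]$ into intervals of length $2N\varepsilon_n$. Then $Z_n$ is tridiagonal for the corresponding spectral projections of $\varphi_j$, so $\|[\varphi_j,Z_n]\|=O(\varepsilon_n)$.

Let $\emptyset\ne J\subset\{1,\dots,N\}$. Let $\cB_{J,n}\subset\cB$ be the closure of the set of $Z$ such that, for the $n$-th position, $1_\mu Z(g)1_{\mu'}=0$ unless $w_j(\mu)$ and $gw_j(\mu')$ are defined and equal for all $j\in J$. Choose a representative in each $G$-orbit of tuples $(w_j)_{j\in J}$, and conjugate by elements $u_g$ moving each tuple to its representative. This identifies $\cB_{J,n}$ with a direct sum of algebras $\cK\otimes(A\rtimes_rH)$, where $H$ is the stabilizer of a tuple. These algebras are stable and have zero $K$-theory. As $K$-theory commutes with products of stable algebras \cite[\S2.7]{WY}, the algebra $\cB_J=\prod_n\cB_{J,n}/\bigoplus_n\cB_{J,n}$ has zero $K$-theory.

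Let $\mathcal C$ consist of the $f\in C_0((0,1]^N,\cB_\infty)$ such that $f(y)\in\cB_J$ whenever $y_j=1$ for all $j\in J$. Filtering by the faces of the cube shows that $C_0((0,1)^N,\cB_\infty)\to\mathcal C$ is an isomorphism on $K$-theory. For $s\in[0,N]$ define a $*$-homomorphism
\[C_0((0,1)^N)\otimes\cQ\to\mathcal C,\qquad f\otimes Z\mapsto\big(y\mapsto f(y-s\varphi)Z\big),\]
where $f$ is extended by zero. To check the boundary condition, suppose $y_j=1$ for $j\in J$. Then $f(y-s\varphi)Z$ is a limit of elements $f_1(\varphi)Zf_2(\varphi)$, with $f_1,f_2$ supported where all $\varphi_j$, $j\in J$, exceed some $c>0$. These elements lie in $\cB_J$.

At $s=0$ the homomorphism is the inclusion. At $s=N$ it is zero, because $\max_j\varphi_j\ge1/N$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}, assuming Theorem \ref{homot}]
We first pass from one factor to $m$. In each $G$-orbit of factors choose one, $X_i$, and apply Theorem \ref{homot} to its stabilizer. For $j$ in this orbit choose $g_j$ with $g_jX_i=X_j$, and take copies $\cH_j,\Theta_j,T_j$ of the data for $X_i$. Let $g$ map the $j$-th copy to the $gj$-th through $g_{gj}^{-1}gg_j$. This gives moderate representations of $G$ on $\cH_1\ho\cdots\ho\cH_m$. By the symmetry of $\nabla$, they form cycles with $(\Theta_1\ho\cdots\ho\Theta_m)\circ\nabla$. The construction preserves homotopies and trivial cycles. Using product measures as positions, it also preserves controlled cycles. So a trivial cycle for $G$ is homotopic to one controlled over $W=\prod T_j$. Every open subgroup with a finite orbit in $W$ belongs to $\cF$.

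By suspension it suffices to treat $K_0$. After passing to matrices, write a class as $[p]-[p_0]$, where $p$ is a projection over $B^+$ with scalar part $p_0$. Choose a self-adjoint $a=p_0+b$ within $1/10$ of $p$, with $b$ a matrix over $C_c(G,A)$. Then $\|a^2-a\|<1/4$.

Let $(\pi,\Theta)$ be a cycle. By Lemma \ref{higson} applied to $a^2-a$, the spectrum of $p_0+\Pi(b)$ avoids the line $\operatorname{Re}z=1/2$. Let $P$ be the orthogonal projection onto the range of the Riesz idempotent for the right half-plane. It is even. It commutes with $\Theta(\cS)$ modulo null sequences, since that commutant is a $C^*$-algebra.

Put $\cJ=\cS\rtimes\Z/2$, the algebra of functions in $C_0([0,\infty),M_2)$ that are diagonal at $0$. Choose $\kappa\in K_0(\cJ)$ with image $1$ under the character that evaluates at $0$ and is trivial on $\Z/2$. Together with the grading operator, $\Theta$ defines a $*$-homomorphism on $\cJ$. So do $P\Theta$ and $p_0\Theta$. Set
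\[I(\pi,\Theta)=(P\Theta)_*\kappa-(p_0\Theta)_*\kappa\ \in\ \textstyle\prod_nK_0(B^+)\big/\bigoplus_nK_0(B^+).\]
This is homotopy invariant, since $P$ varies norm continuously along a homotopy. For a trivial cycle it is the constant sequence $[p]-[p_0]$. For a controlled cycle, $\Pi$ extends to $B$ by Fell's absorption principle. Then $\Pi$ and $\Theta$ define a $*$-homomorphism $B\otimes\cJ\to\cQ$, and $I(\pi,\Theta)$ is the image of $([p]-[p_0])\times\kappa$. It vanishes by Lemma \ref{MV}. Hence $[p]=[p_0]$.
\end{proof}

\section{The case of trees}

This section only illustrates the construction. Let $X$ be a tree, and let $\lambda$ be the representation on the $\ell^2$ space of its vertices and oriented edges. Let $R_x$ send each vertex other than $x$ to its neighbour towards $x$, and let it kill $x$ and the edges. As in \cite{PS}, put
\[\pi_t(g)=(1-tR_x)^{-1}\lambda(g)(1-tR_x),\qquad 0\le t\le1 .\]
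The operators $R_x$ and $R_{gx}$ agree off the segment $[x,gx]$. So $\pi_t(g)-\lambda(g)$ has finite rank and polynomial norm, even when $R_x$ is unbounded. The representation $\pi_1$ commutes with $(1-R_x)^{-1}\partial(1-R_x)$. This is the Julg--Valette operator \cite{JV}, which sends an edge to its endpoint farthest from $x$, up to sign. Outside a finite set, that endpoint serves as a position.

In general we need a substitute for $R_x$ (Section 3) and a substitute for the farthest endpoint (Section 4). Moreover $\pi_t(g)-\lambda(g)$ will no longer be compact, which is corrected in Section 5. From now on $X$ is as in Theorem \ref{homot}. We assume that it has an edge, the other case being trivial.

\section{Construction of the spaces and operators}

\subsection{Angles}

This subsection applies to any uniformly fine hyperbolic graph. We write $[a,b]$ for a geodesic and $(a|b)_z$ for the Gromov product. The \emph{angle} of two edges $vw,vw'$ is the distance from $w$ to $w'$ in the graph with $v$ removed. By uniform fineness, boundedly many edges make a bounded angle with a given edge. For $a\ne v$, let $\pr_v(a)$ be the set of first edges of geodesics from $v$ to $a$. Let $\angle_v(a,b)$ be the largest angle between an element of $\pr_v(a)$ and one of $\pr_v(b)$.

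We use two facts about hyperbolic graphs \cite[\S1]{CD}, valid for some $\theta\ge1$. If a geodesic $[a,b]$ avoids $v$, then $\angle_v(a,b)\le\theta$. In a geodesic triangle, each edge of one side lies, together with an edge of another side, on a path of length at most $\theta$ whose angles are at most $\theta$.

Call two edges adjacent if they meet at an angle at most $\theta$. Let $D$ be the resulting path metric on edges, which may take the value $\infty$. Its balls of a given radius have bounded cardinality, and $|d(v,e)-d(v,e')|\le D(e,e')$. For an edge $e$, put $\pr_v(e)=\bigcup_{a\in e,\,a\neq v}\pr_v(a)$. For vertices or edges $s,s'$, let $D_v(s,s')$ be the largest $D$-distance between an element of $\pr_v(s)$ and one of $\pr_v(s')$. It satisfies the triangle inequality, and the following hold.
\begin{itemize}
\item[(A1)] If a geodesic $[a,b]$ avoids $v$, then $D_v(a,b)\le1$. In particular $D_v(e,e)\le 1$.
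\item[(A2)] Each edge of $[a,b]$ is within $D$-distance $k\theta$ of an edge of any concatenation of $k+1\ge2$ geodesics leading from $a$ to $b$.
\item[(A3)] $D_v(e,e')\le2D(e,e')+1$.
\end{itemize}
For (A3), note that if $e$ and $e'$ share a vertex $w\ne v$, then both projections contain $\pr_v(w)$.

\begin{lem}\label{colour}
For each integer $R\ge1$, the vertices split into $O(R)$ classes, each a union of sets of diameter $O(R)$ at mutual distance more than $2R$.
\end{lem}

\begin{proof}
Fix $x$, and let the ball $B(x,3R)$ be one class. If $d(x,v)=n>3R$, choose a geodesic $[x,v]$ and let $e_v$ be its edge between the spheres of radii $n-3R-1$ and $n-3R$.

Suppose that $d(x,v')=n$ too and that $d(v,v')\le2R$. By hyperbolicity, $d(e_v,e_{v'})$ is bounded. A vertex $w$ with $d(x,w)<n-3R$ avoids $[v,v']$ and the segments from the outer endpoints of $e_v,e_{v'}$ to $v,v'$. Any other vertex avoids the segments from the inner endpoints to $x$. In both cases (A1) gives $D_w(e_v,e_{v'})\le5$. Applying this along a shortest path between the two edges gives $D(e_v,e_{v'})\le C$, with $C$ independent of $R$.

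Colour the edges with finitely many colours so that distinct edges of one colour are more than $C$ apart. Classify $v$ by $n$ modulo $2R+1$ and by the colour of $e_v$. The required sets are the fibres of $v\mapsto e_v$.
\end{proof}

\subsection{The hull $T$}

Write $d_a=d(a,\cdot)$ for $a\in X$. Let $L$ be the set of functions
\[f=\max_{a\in E}\,(d_a+c_a),\qquad E\subset X\text{ finite and nonempty},\quad c_a\in\Z .\]
It is ordered pointwise and closed under the maximum $\vee$. Its elements are $1$-Lipschitz, and any two differ by a bounded function. Let $T$ be $L$ modulo constants, with the metric
\[d(f,f')=\max(f-f')-\min(f-f').\]
Join two points of $T$ by an edge when their distance is $1$. The set $T$ is countable, and $G$ acts on it with open stabilizers.

For $u\in T$ and $f\in L$, let $u_f$ be the least representative of $u$ with $u_f\ge f$. Thus $d(u,f)=\max(u_f-f)$. For $k\in\N$ put
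\[r^u_kf=f\vee(u_f-k).\]
Then $r^u_jr^u_k=r^u_{\min(j,k)}$, and $r^u_kf=f$ if $k\ge d(u,f)$. For $k\le d(u,f)$ we have $d(u,r^u_kf)=k$ and $d(f,r^u_kf)=\max(r^u_kf-f)=d(u,f)-k$. So $d$ is the path metric of $T$, and the $r^u_kf$ form a geodesic from $f$ to $u$, which we call \emph{canonical}. The formula also gives:
\begin{itemize}
\item[(R1)] If $f\le f'\le r^u_jf$, then $u_{f'}=u_f$ and $r_j^uf'=r_j^uf$.
\item[(R2)] An initial segment of a canonical geodesic is canonical.
\end{itemize}

\begin{prop}\label{hull}
\textup{a)} The graph $T$ is hyperbolic and uniformly fine.

\noindent\textup{b)} Each $f\in L$ attains its minimum on a nonempty finite subset of $X$.

\noindent\textup{c)} There are $N_0\in\N$ and a $G$-invariant strictly increasing function $\nu:L\to\Z$ such that $\nu(f+1)=\nu(f)+N_0$.
\end{prop}

\begin{proof}
\emph{Hyperbolicity.} Let $z$ minimize $f$, and normalize by $f(z)=0$. We claim that
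\begin{equation}\label{rough}
d_z-C_0\le f\le d_z,\qquad C_0=2\delta+1 .
\end{equation}
Only the lower bound at points $y$ with $d(z,y)>\delta$ needs proof. Take $w\in[z,y]$ at distance $\delta+1$ from $z$. The four-point inequality, applied to each $a\in E$, gives $0\le f(w)\le\max(-1,f(y)-d(w,y)+\delta)$, which proves the claim. So $T$ lies within bounded distance of the points $d_z$. Since $d(d_z,d_{z'})=2d(z,z')$, it is hyperbolic.

\emph{Directions.} For $w\in X$ put
\[A_w(f)=\{y:f(y)<f(w)+d(w,y)\}.\]
This set is empty exactly when $f=d_w$ in $T$. It contains $z$ if $w\ne z$. Choose $a\in E$ with $f(w)=d_a(w)+c_a$. If $y\in A_w(f)$, then $d(a,y)<d(a,w)+d(w,y)$, so $[a,y]$ avoids $w$. Hence
\begin{equation}\label{dir}
\angle_w(y,y')\le2\theta\qquad\text{for }y,y'\in A_w(f).
\end{equation}
If $f\ne d_z$ in $T$, a \emph{marking} of $f$ is a pair $(z,e)$, where $z$ minimizes $f$ and $e\in\pr_z(y_0)$ for some $y_0\in A_z(f)$.

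\emph{Boundedly many points have a given marking.} Put $n_1=C_0+\delta$ and $n_0=n_1+\delta+1$. Consider the geodesics from $z$ of length at most $n_0$ whose angles, including the angle of the first edge with $e$, are at most $3\theta$. Let $\Sigma$ be the set of their endpoints. It has bounded cardinality.

Let $y_1\notin\Sigma$ with $d(z,y_1)\le n_0$, and let $w\in\Sigma$ be the first vertex of $[z,y_1]$ at which the angle exceeds $3\theta$. Then $y_1$ makes an angle greater than $3\theta$ at $w$ with a point of $A_w(f)$, namely $z$ or $y_0$. By \eqref{dir},
\begin{equation}\label{behind}
f(y)=f(w)+d(w,y)\qquad\text{whenever $[y_1,y]$ avoids }w.
\end{equation}
Taking $y=y_1$ and using \eqref{rough}, we see that all minimizers lie in $\Sigma$. This proves b), which is clear for $f=d_z$.

We claim that for all $a\in E$ and $y\in X$ there is $w\in\Sigma$ with
\begin{equation}\label{gate}
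c_a+d(a,w)+d(w,y)\le f(y).
\end{equation}
We first find a solution $y_1$ of \eqref{gate} in the ball $B(z,n_0)$. If $(a|y)_z<n_1$, then $[a,y]$ meets this ball, and any point of $[a,y]$ is a solution. Otherwise take $y_1\in[z,y]$ at distance $n_1$ from $z$. The four-point inequality gives $d(a,y_1)\le d(a,z)-n_1+\delta$. So the left side of \eqref{gate} is at most $d(z,y)-2n_1+\delta\le f(y)$. If $y_1\notin\Sigma$, take $w$ as above. Either $w\in[y_1,y]$ or \eqref{behind} holds, and in both cases $w$ solves \eqref{gate}.

It follows that
\[f=\max_{a\in E}\ \min_{w\in\Sigma}\ \big(c_a+d(a,w)+d_w\big).\]
We may assume that each $d_a+c_a$ equals $f$ somewhere. Then $c_a+d(a,z)\in[-C_0,0]$ by \eqref{rough}, so the integers $c_a+d(a,w)$ are bounded. This bounds the number of $f$ with marking $(z,e)$.

\emph{Fineness.} Each edge of $T$ has an endpoint $f$ that is not a distance function. Fix a marking $(z,e)$ of $f$. It suffices to bound the number of vertices $f'$ on circuits of length at most $n$ through $f$. Let $z'$ minimize $f'$. By \eqref{rough}, $d(z,z')$ is bounded in terms of $n$.

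If $f_1\le f_2\le f_1+1$, then one of $A_w(f_1)$, $A_w(f_2)$ contains the other. If $f'\ne d_w$ in $T$, one of the two arcs from $f$ to $f'$ avoids $d_w$. Along this arc the sets $A_w$ are nonempty. So \eqref{dir} gives $\angle_w(y,y')\le2\theta(n+1)$ for $y\in A_w(f)$ and $y'\in A_w(f')$. This bounds all the angles of the path made of $e$, of $[z,z']$ and, if $f'\neq d_{z'}$, of a marking edge of $f'$ at $z'$. There are thus boundedly many choices for $z'$ and the marking, hence for $f'$.

\emph{The function $\nu$.} Let $f_1<\dots<f_n$ all have minimum $0$, and let $z$ minimize $f_n$. Then $f_{n-1}<d_z$, and $\emptyset\ne A_z(f_{n-1})\subset A_z(f_i)$ for $i<n$. So $f_1,\dots,f_{n-1}$ share a marking, and $n$ is at most a constant $N_0$. For $\min f=0$, let $\nu(f)\in[1,N_0]$ be the largest cardinality of such a chain ending at $f$. Extend $\nu$ by $\nu(f+1)=\nu(f)+N_0$.
\end{proof}

Part b) provides the equivariant map required in Theorem \ref{homot}. From now on $d,D,\pr,\theta$ refer to the graph $T$. We let $\delta\in\N$ be such that geodesics $[f,u]$ and $[f,u']$ of $T$ stay $\delta$-close up to time $(u|u')_f$.

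\subsection{The operators}

Let $\Delta$ be the set of nonempty finite cliques of $T$, called simplices. Their exterior products span the space $\C[\Delta]$ of oriented chains, with boundary $\partial$. They form, up to sign, an orthonormal basis of $\ell^2(\Delta)$, which is graded by the parity of the dimension. Let $\lambda$ be the unitary representation of $G$ on $\ell^2(\Delta)$.

Fix $u\in L$, and represent each vertex by the function $f$ with $u_f=u$. The difference of two such functions takes both a nonnegative and a nonpositive value. So the vertices of a simplex $\sigma$ form a chain
\[f_0<\dots<f_p\le f_0+1 .\]
In particular each $r^u_k$ is simplicial. The \emph{level} of $\sigma$ is $\ell=d(u,f_0)$, the largest distance from $u$ to a vertex. For $\sigma\ne\{u\}$, put $r=r^u_{\ell-1}$, and let $e_u(\sigma)$ be the edge from $f_0$ to $rf_0$. For $t\in[0,1]$ put
\[R_{u,t}\,\sigma=t^{\sum_i(\nu(rf_i)-\nu(f_i))}\ rf_0\wedge\dots\wedge rf_p,\qquad R_{u,t}\{u\}=0 .\]
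The exponent lies between $1$ and $N_0(p+1)$. The operator $R_{u,t}$ lowers the level by one, so $U_{u,t}=1-R_{u,t}$ is invertible on $\C[\Delta]$. Put
\[c_t(u,u')=U_{u,t}^{-1}U_{u',t},\qquad \partial^u=U_{u,1}^{-1}\,\partial\,U_{u,1}.\]

By (A1),
\begin{equation}\label{desc}
\text{an edge $bb'$ with $d(u,b')\le d(u,b)$ is within $D$-distance $1$ of all of }\pr_b(u).
\end{equation}
This applies to the edges $f_0f_i$. Hence the dimension of the simplices is bounded, and $e_u$ has fibres of bounded size. It also follows, using (A1) when $\sigma$ is a vertex, that
\begin{equation}\label{loc}
D(e_u(\sigma),e_{u'}(\sigma))\le2\qquad\text{unless $\sigma$ is a vertex of }[u,u'].
\end{equation}
We measure propagation by $D(e_u(\sigma),e_u(\tau))$, placing $\{u\}$ at infinite distance from the other simplices. A matrix with bounded entries and finite propagation is bounded on $\ell^2(\Delta)$.

\begin{lem}\label{acyclic}
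The operator $\partial^u$ is bounded and has finite propagation. There is a bounded operator $h$ such that $1-\partial^uh-h\partial^u$ is the orthogonal projection onto $\{u\}$.
\end{lem}

\begin{proof}
Let $\sigma$ have level $\ell\ge1$. The operator $1-r$ commutes with $\partial$ and kills the faces of lower level. So $\partial^u\sigma$ is the part of $\partial\sigma$ of level $\ell$, and \eqref{desc} bounds the propagation. Put $h\{u\}=0$ and
\[h\sigma=-\sum_i(-1)^if_0\wedge\dots\wedge f_i\wedge rf_i\wedge\dots\wedge rf_p .\]
As $rf_p\le f_0+1$, each nonzero term is a simplex. It has the same level and the same edge $e_u$ as $\sigma$, so $h$ is bounded. The formula is the prism homotopy between $1$ and $r$ on the ball of radius $\ell$, and it vanishes on simplices of lower level. Taking the part of level $\ell$ in the prism identity gives the result.
\end{proof}

Say that $\sigma$ is \emph{$M$-far} from $[u,u']$ if $\sigma\ne\{u\}$ and $D(e_u(\sigma),e)>M$ for every edge $e$ of $[u,u']$. By \eqref{desc} and \eqref{loc}, for $M\ge2$ this implies that $\sigma$ is $(M-2)$-far from $[u',u]$. The next lemma is the key point.

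\begin{lem}\label{merge}
There are constants $M_0$ and $C$ with the following property. If $\sigma$ is $M_0$-far from $[u,u']$, then $c_t(u,u')\sigma$ is a sum of at most $C$ terms $\pm t^j\tau$, with $0\le j\le C$ and $D(e_u(\tau),e_u(\sigma))\le C$.
\end{lem}

\begin{proof}
Let $a=a_0,a_1,\dots$ be the canonical geodesic from the least vertex of $\sigma$ to $u$. Put $\epsilon_i=a_ia_{i+1}$, so that $\epsilon_0=e_u(\sigma)$. Take $n=(\delta+6)(\theta+1)$ and $M_0=3n+\theta+2$.

\emph{First case: for some $1\le i\le n$, either $a_i=u$ or $D_{a_i}(a,u)>3$.} Let $w=a_i$ be the first such vertex, so that $D(\epsilon_0,\epsilon_{i-1})\le3n$. We claim that $w=u'$ or $D_w(a,u')>2$. If $w\notin[u,u']$, this follows from (A1). If $w\in[u,u']$ and $w\ne u'$, then $\pr_w(u')$ contains an edge of $[u,u']$, and this edge is more than $2$ away from $\epsilon_{i-1}$.

By (A1), every geodesic from a vertex of $\sigma$ to $u$ or to $u'$ therefore passes through $w$. By (R2), $R_{u,t}\sigma=R_{w,t}\sigma=R_{u',t}\sigma$. So $c_t(u,u')\sigma=\sigma$.

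\emph{Second case: there is no such $i$.} Then $D(\epsilon_0,\epsilon_i)\le3n$ for $i\le n$. By (A2), $\epsilon_n$ is within $\theta$ of an edge of $[a,u']$. Hence $(u|u')_f\ge n-\theta-2>\delta$ for each vertex $f$ of $\sigma$.

Let $\phi,\phi'\in L$ be reached from $f$ after $\delta+1$ steps of the canonical geodesics to $u$ and $u'$. Then $\max(\phi-f)=\max(\phi'-f)=\delta+1$, so $\phi-\phi'$ takes a nonnegative value. As $d(\phi,\phi')\le\delta$, we get $\phi'-\delta\le\phi$. The first step from $f$ towards $u'$ is $f\vee(\phi'-\delta)$, which is thus at most $\phi$.

Let $\ell$ be the level of $\sigma$ for $u$, and put $j=\ell-\delta-2$. We have shown that $R_{u',t}$ replaces each vertex $f$ by some $f'$ with $f\le f'\le r^u_jf$. By (R1), $r^u_jf'=r^u_jf$ in $L$. If $R_{u',1}\sigma=0$, this gives $R_{u,t}^{\ell-j}\sigma=0$. Otherwise $R_{u',1}\sigma$ has some level $\ell'\in[j,\ell]$, and
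\[R_{u,t}^{\ell-j}\sigma=R_{u,t}^{\ell'-j}R_{u',t}\sigma,\]
the exponent of $t$ being $\sum_f(\nu(r^u_jf)-\nu(f))$ on both sides. So in the sum
\[c_t(u,u')\sigma=\sum_{i\ge0}R_{u,t}^i\sigma-\sum_{i\ge0}R_{u,t}^iR_{u',t}\sigma\]
all terms of level at most $j$ cancel. At most $2\delta+4$ terms remain, with bounded exponents.

For a remaining simplex $\tau$, the edge $e_u(\tau)$ ends a path from $a$, of length at most $\delta+4$, along which $d(u,\cdot)$ does not increase. By induction, the edges of such a path stay at bounded $D$-distance from $\epsilon_0$. Indeed, by \eqref{desc} the next edge $bb'$ is within $1$ of the first edge of $[b,u]$. By (A2), that edge is within $(\delta+4)\theta$ of an earlier edge of the path or of some $\epsilon_i$. In the latter case $i\le n$, by the choice of $n$.
\end{proof}

\begin{cor}\label{growth}
The operator $c_t(u,u')$ is a polynomial in $t$ with bounded coefficients, equal to $1$ at $t=0$. It is the sum of an operator of finite propagation and one of finite rank, and $\|c_t(u,u')\|\le C(1+d(u,u'))^2$.
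\end{cor}

\begin{proof}
The columns covered by Lemma \ref{merge} form an operator of uniformly bounded norm and propagation. There are $O(1+d(u,u'))$ other columns. Each has $\ell^1$ norm $O(1+d(u,u'))$, since that bounds the level of its simplex.
\end{proof}

\section{Construction of the measures}

Identify $x$ with $d_x\in T$. Write $e(\sigma)=e_x(\sigma)$ and $D(\sigma,\tau)=D(e(\sigma),e(\tau))$. ``Almost all'' means all but finitely many, and $\sigma\to\infty$ means that $\sigma$ leaves every finite set. By \eqref{loc}, for each $g$ we have $D(e(g\sigma),ge(\sigma))\le2$ for almost all $\sigma$.

The identity component $G^\circ$ acts trivially. Choose an open subgroup $G_0$ fixing $x$, with $G_0/G^\circ$ compact. Its orbits in $T$ are finite. Exhaust $G$ by increasing symmetric sets $S_n\supset G_0$, each a finite union of double cosets of $G_0$.

An \emph{$n$-cutoff} for a finite set $\Delta'\subset\Delta$ is a $G_0$-invariant finitely supported function $\chi:\Delta\to[0,1]$, equal to $1$ on $\Delta'$, such that $|\chi(\sigma)-\chi(\tau)|\le1/n$ whenever $\tau\in S_n\sigma$ or $D(\sigma,\tau)\le n$. These pairs $(\sigma,\tau)$ form a locally finite graph, so a suitable function of the distance to $G_0\Delta'$ in that graph is an $n$-cutoff.

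For nonempty finite sets $Y_1\subset\dots\subset Y_n$, let $\langle Y\rangle$ be the average of their uniform probability measures. Suppose that $Y'$ is another such sequence, with $Y_k\subset Y'_{k+j}$ and $Y'_k\subset Y_{k+j}$ for $k+j\le n$. Then
\begin{equation}\label{nest}
\|\langle Y\rangle-\langle Y'\rangle\|_1\le4j\,(1+\log|Y_n|)/n .
\end{equation}
Indeed, for $j<k\le n-j$ the two $k$-th measures differ by at most $2\log(|Y_{k+j}|/|Y_{k-j}|)$, and this sum telescopes.

\subsection{Stopping at a large angle}

Fix integers $n>2\theta+3$ and $l$, and an edge $b_0$ at $x$. For $1\le k\le n$, a pair of edges $(e',b)$ is \emph{$k$-admissible} for an edge $e$ if $D(e,e')\le k$ and $b\in S_n^kb_0$. A \emph{geodesic of the pair} is a geodesic $v_0,v_1,\dots$ from an endpoint of $e'$ to an endpoint of $b$. By (A1), a vertex $v$ with $D_v(e',b)>3$ lies on all of them.

Call $v$ a \emph{cut vertex} of the pair if $D_v(e',b)>10n+10$. Call $v_i$ \emph{regular} if $i\le l$ and none of $v_0,\dots,v_{i-1}$ is a cut vertex. Let $\Reg_k(e)$ be the set of regular vertices on geodesics of $k$-admissible pairs. Let $\Cut_k(e)$ be the set of those that are regular and cut for the same pair. Both families are $G_0$-equivariant, and both satisfy the inclusions
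\[\Reg_k(e)\subset\Reg_{k+1}(e')\ \text{ if }D(e,e')\le1,\qquad g\Reg_k(e)\subset\Reg_{k+1}(ge)\ \text{ if }g\in S_n .\]

\begin{lem}\label{stop}
Given $n$ and $l$, the following hold for almost all $e$.

\noindent\textup{a)} Each geodesic of an $n$-admissible pair has a regular cut vertex or a regular vertex $v_l$.

\noindent\textup{b)} Each $v\in\Reg_n(e)$ is an endpoint of an edge $\epsilon$ with $D(e,\epsilon)\le n+l(10n+10)$. If $d(v,e)\ge2n$, then $\epsilon$ is within $2\theta$ of an edge of any geodesic from an endpoint of $e$ to $x$.

\noindent\textup{c)} If $v\in\Cut_n(e)$, then $D_v(e',b)>6n$ for every $n$-admissible pair. Moreover $|\Cut_n(e)|\le2$.
\end{lem}

\begin{proof}
Let $\mathcal E$ consist of $S_n^nb_0$ and all edges of geodesics between endpoints of its members. By (A2) it is finite, so we may assume that $e$ is as far from $\mathcal E$ for $D$ as we like.

Extend a geodesic of $(e',b)$ by $e'$ at the start and by $b$ at the end. At a vertex that is not cut, the two consecutive edges are within $10n+10$ of each other. This gives a), since otherwise $D(e,b)$ would be bounded. It also gives the first part of b), with $\epsilon$ the edge entering $v$. For the second part, apply (A2) to the path from $v_0$ to an endpoint of $e$, then to $x$, then to the endpoint of $b$. The first segment has length at most $n+2$ and the last lies in $\mathcal E$. So only the middle one can come within $2\theta$ of $\epsilon$.

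For c), let $v$ be a regular cut vertex of $(e',b)$, and let $(e'',b')$ be $n$-admissible. By (A3), $D_v(e',e'')\le4n+1$. If $v$ lies on a geodesic between endpoints of $b$ and $b'$, then $\pr_v(b')$ meets $\mathcal E$, while $\pr_v(e'')$ is at bounded distance from $e$. Otherwise $D_v(b,b')\le3$. In both cases $D_v(e'',b')>6n$.

So the vertices of $\Cut_n(e)$ lie on all geodesics of all admissible pairs. They always occur in the same order. For suppose that $v$ precedes $w$ for $(e',b)$ and follows it for $(e'',b')$. Then $\pr_v(w)$ meets both $\pr_v(b)$ and $\pr_v(e'')$, so $D_v(e'',b)\le3$, a contradiction.

Finally, suppose that there were three such vertices $w_1,w_2,w_3$, in this order. For every admissible pair, $\pr_{w_2}(e')=\pr_{w_2}(w_1)$ and $\pr_{w_2}(b)=\pr_{w_2}(w_3)$. So $D_{w_2}(e',b)$ does not depend on the pair. Then $w_2$ is a cut vertex of every pair, and $w_3$ is never regular, which is absurd.
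\end{proof}

\subsection{An averaged distance}

\begin{prop}\label{zeta}
There is a $G_0$-equivariant family $(\zeta_\sigma)_{\sigma\in\Delta}$ of finitely supported probability measures on $T$ with the following properties.

\noindent\textup{a)} As $\sigma\to\infty$, $\|\zeta_\tau-\zeta_\sigma\|_1\to0$ if $D(\sigma,\tau)$ stays bounded, and $\|\zeta_{g\sigma}-g\zeta_\sigma\|_1\to0$ for each $g$.

\noindent\textup{b)} There is $C$ such that $d(x,z)+d(z,\sigma)\le d(x,\sigma)+C$ for all $z\in\supp\zeta_\sigma$.

\noindent\textup{c)} For each $M$, almost every $\sigma$ is $M$-far from every $[x,z]$ with $z\in\supp\zeta_\sigma$.
\end{prop}

\begin{proof}
Given $n$, take $l=5n$ and
\[Y_k(e)=\Cut_k(e)\cup\{v\in\Reg_k(e):d(v,e)\ge3n-k\}.\]
By Lemma \ref{stop}, for almost all $e$ these sets are nonempty and have $O(n)$ elements. Put $\zeta^n_\sigma=\langle Y(e(\sigma))\rangle$. By \eqref{nest}, for almost all $\sigma$ the differences in a) are $O(j\log n/n)$ when $D(\sigma,\tau)\le j\le n$, and $O(\log n/n)$ when $g\in S_n$.

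Let $z\in Y_n(e)$. It lies within a uniform distance of a geodesic from $e$ to $x$, which gives b). If $z\notin\Cut_n(e)$, it follows that $d(e,[x,z])\ge2n-O(1)$. If $z\in\Cut_n(e)$ and $\epsilon$ is an edge of $[x,z]$, then $D_z(\epsilon,b_0)\le2$ while $D_z(e,b_0)>6n$. By (A3), $D(e,\epsilon)\ge3n-2$. So in both cases $\sigma$ is $(2n-O(1))$-far from $[x,z]$.

Starting from a large $n_0$, choose inductively $n$-cutoffs $\chi_n$ for finite sets that exhaust $\Delta$. We require the $n$-th set to contain $\supp\chi_{n-1}$ and all exceptions to the statements above. Put
\[\zeta_\sigma=\chi_{n_0}(\sigma)\,1_{\{x\}}+\sum_{n\ge n_0}(\chi_{n+1}-\chi_n)(\sigma)\,\zeta^n_\sigma .\]
At most two terms are nonzero, and their indices tend to infinity with $\sigma$. The three properties follow.
\end{proof}

Define
\[\rho(\sigma)=\sum_z\zeta_\sigma(z)\big(d(x,z)+d(z,\sigma)\big),\qquad
\eta_\sigma(v)=\sum_z\zeta_\sigma(z)\big(d(z,\sigma)-d(z,v)\big).\]
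By b), $\rho-d(x,\cdot)$ is bounded. The function $\eta_\sigma$ is $1$-Lipschitz, and $|\eta_\sigma(v)|\le d(\sigma,v)+1$. Let $\sigma\to\infty$, with $g$ fixed and with $D(\sigma,\tau)$ and $d(\sigma,v)$ bounded. Then
\begin{gather}
\beta_g(\sigma):=\rho(g^{-1}\sigma)-\rho(\sigma)=\sum_z\zeta_\sigma(z)\big(d(gx,z)-d(x,z)\big)+o(1),\label{beta}\\
\eta_{g\sigma}(gv)=\eta_\sigma(v)+o(1),\qquad \eta_\tau(v)-\rho(\tau)=\eta_\sigma(v)-\rho(\sigma)+o(1).\label{eta}
\end{gather}
Each of these compares the integrals of one function against two measures that are close by a). The three functions of $z$ are $d(gx,z)+d(z,\sigma)$, $d(z,\sigma)-d(z,v)$ and $d(x,z)+d(z,v)$. By b), each has bounded oscillation on the union of the two supports, which proves the estimates. By \eqref{beta} and a), $\beta_g$ is bounded and \emph{slowly varying}, meaning that $\beta_g(\sigma)-\beta_g(\tau)\to0$ as $\sigma\to\infty$ with $D(\sigma,\tau)$ bounded.

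\subsection{The positions}

The measures $\zeta_\sigma$ may have many atoms. To bound the number of atoms, we let a real variable $y$ prescribe how far to travel from $\sigma$ towards $x$.

\begin{prop}\label{pos}
There are constants $N,C$ with the following property. For each large $n$ there are a finite set $\Delta_n$ and a Borel map
\[\mu_n:(\Delta\setminus\Delta_n)\times[-n^2,n^2]\to\Prob_N(T)\]
with countable image such that, wherever the terms are defined:

\noindent\textup{a)} $\|\mu_n(g\sigma,y)-g\mu_n(\sigma,y)\|_1\le C/n$ for $g\in S_n$;

\noindent\textup{b)} $\|\mu_n(\tau,y')-\mu_n(\sigma,y)\|_1\le Cj/n$ whenever $1\le j\le n$, $D(\sigma,\tau)\le j$ and
\[|y'-y-\rho(\tau)+\rho(\sigma)|\le j/n .\]
\end{prop}

\begin{proof}
Take $l=4n^2$ and $\mu_n(\sigma,y)=\langle Y(\sigma,y)\rangle$, where
\[Y_k(\sigma,y)=\Cut_k(e(\sigma))\cup\{v\in\Reg_k(e(\sigma)):|\eta_\sigma(v)-y-2n^2|\le1+k/n\}.\]
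Let $a$ be the least vertex of $\sigma$, and let $v\in\Reg_n(e(\sigma))$ satisfy $d(v,e(\sigma))\ge2n$. By Lemma \ref{stop} b), an edge at $v$ is within $2\theta$ of an edge $\epsilon$ of $[a,x]$, and $D(\epsilon,e(\sigma))$ is bounded in terms of $n$. For almost all $\sigma$, Proposition \ref{zeta} c) and (A2) show that $\epsilon$ is within $\theta$ of an edge of $[a,z]$, for every $z\in\supp\zeta_\sigma$. Hence $|\eta_\sigma(v)-d(\sigma,v)|$ is bounded independently of $n$.

The second set in the definition of $Y_k$ is therefore attached to a segment of $[a,x]$ of bounded length. With Lemma \ref{stop} c), this gives $|Y_k|\le N$ for a constant $N$ independent of $n$.

The sets are nonempty. Indeed, if a geodesic of $(e(\sigma),b_0)$ has no regular cut vertex, then $v_0,\dots,v_l$ are regular. Along them $\eta_\sigma$ goes from at most $2$ to at least $4n^2-O(1)$, in steps of size at most $1$.

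Finally, by \eqref{eta}, for almost all $\sigma$ the sequences of sets being compared are nested with shift at most $3$ in a) and at most $j+1$ in b). Apply \eqref{nest}.
\end{proof}

\section{End of the homotopy}

Let $\cU$ be the $C^*$-algebra on $\ell^2(\Delta)$ generated by the compact operators and the bounded operators of finite propagation for $D$. By \eqref{loc}, conjugation by $\lambda(g)$ preserves finite propagation modulo compact operators. Bounded slowly varying functions commute with $\cU$ modulo compact operators.

\begin{prop}\label{JVprop}
There are an odd self-adjoint operator $F\in\cU$ and a path $(\pi_t)_{t\in[0,1]}$ of moderate representations on $\ell^2(\Delta)$ such that:

\noindent\textup{a)} $\pi_0=\lambda$, $\pi_t=\lambda$ on $G_0$, and $\pi_t(g)-\lambda(g)$ is compact and norm continuous in $t$;

\noindent\textup{b)} $F$ commutes with $\pi_1$, and $1-F^2$ is the projection onto an even $\pi_1$-invariant unit vector.
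\end{prop}

\begin{proof}
\emph{The initial path.} Put
\[\varpi_t(g)=U_{x,t}^{-1}\lambda(g)U_{x,t}=c_t(x,gx)\lambda(g).\]
By Corollary \ref{growth}, these are moderate representations, smooth in $t$. They equal $\lambda$ for $t=0$ and on $G_0$. The representation $\varpi_1$ commutes with $\partial^x$. By Lemma \ref{acyclic}, $\partial^x$ has closed range and one-dimensional homology, in degree $0$. The action on this homology is trivial. Indeed, the coefficient of $\{x\}$ is the composite of $U_{x,1}$ with the augmentation, so it is $\varpi_1$-invariant.

\emph{Making the path constant modulo compact operators.} We omit $t$ and write a dot for $d/dt$. For $z\in T$ put
\[\alpha(z)=\dot c(x,z)\,c(z,x)=U_x^{-1}\big(\dot U_zU_z^{-1}-\dot U_xU_x^{-1}\big)U_x .\]
Then $\dot\varpi(g)=\alpha(gx)\varpi(g)$, and the second expression gives
\begin{equation}\label{coc}
\alpha(gz)\varpi(g)=\varpi(g)\alpha(z)+\dot\varpi(g).
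\end{equation}
Apply Lemma \ref{merge} twice, using \eqref{loc}. This gives a constant $M_1$ such that, if $\sigma$ is $M_1$-far from $[x,z]$, then $\alpha(z)\sigma$ is a sum of boundedly many terms $\pm t^j\tau$, with $j$ and $D(\sigma,\tau)$ bounded. By Proposition \ref{zeta} c), this applies to all $z\in\supp\zeta_\sigma$ for $\sigma$ outside a finite $G_0$-invariant set. Put
\[\Xi\sigma=\sum_z\zeta_\sigma(z)\,\alpha(z)\sigma\]
for those $\sigma$, and $\Xi\sigma=0$ for the others. Then $\Xi$ is even, bounded, of finite propagation and norm continuous in $t$. It commutes with $\lambda(G_0)$.

We claim that $Z=\Xi\varpi(g)-\varpi(g)\Xi-\dot\varpi(g)$ is compact. Since $Z\lambda(g)^{-1}$ has finite propagation modulo compact operators, it suffices to show that $Z\sigma\to0$ as $\sigma\to\infty$. For almost all $\sigma$, the vector $\varpi(g)\sigma$ is a bounded combination of simplices $\tau$ at bounded distance from $g\sigma$. These $\tau$ are $M_1$-far from $[x,z]$ for $z\in\supp\zeta_\tau$. They are also $M_1$-far from $[x,gz]$ for $z\in\supp\zeta_\sigma$, by Proposition \ref{zeta} c) and (A2) for the triangle $x,gx,gz$. Since $\|\zeta_\tau-g\zeta_\sigma\|_1\to0$, we get
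\[\Xi\varpi(g)\sigma=\sum_z\zeta_\sigma(z)\,\alpha(gz)\varpi(g)\sigma+o(1).\]
The claim now follows from \eqref{coc}.

Solve $\dot V_t=\Xi_tV_t$ with $V_0=1$. Then $V_t$ is an even invertible element of $\cU$ commuting with $\lambda(G_0)$. The derivative of $V_t^{-1}\varpi_t(g)V_t$ is $-V_t^{-1}ZV_t$, which is compact. So this path satisfies a). Its endpoint $\pi$ commutes with $\partial'=V_1^{-1}\partial^xV_1\in\cU$.

\emph{Splitting the complex.} Since $\lambda$ is unitary, the whole of $C^*(1,\partial')$ commutes with $\lambda(G)$ modulo compact operators, and with $\lambda(G_0)$ exactly. This algebra contains the projections onto
\[\cH_1=\operatorname{im}\partial',\qquad \cH_2=\ker\partial'\ominus\cH_1,\qquad \cH_3=(\ker\partial')^\perp ,\]
and the partial isometry $v$ of the polar decomposition $\partial'=v|\partial'|$. The representation $\pi$ is upper triangular for this decomposition, with compact off-diagonal blocks. It is trivial on the even line $\cH_2$.

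Multiply the block $(i,j)$ by $s^{j-i}$, and let $s$ decrease from $1$ to $0$. This is a path of representations. It ends at a block diagonal one with $\pi_{11}\partial'=\partial'\pi_{33}$. Next replace $\pi_{33}$ by $|\partial'|^s\pi_{33}|\partial'|^{-s}$, and let $s$ increase from $0$ to $1$. Both deformations preserve polynomial growth, are constant on $G_0$, and change $\pi(g)$ only by compact operators. At the end, $v$ intertwines the third block with the first. Take $F=v+v^*$ and concatenate the three paths.
\end{proof}

\begin{proof}[Proof of Theorem \ref{homot}]
\emph{Choice of cutoffs.} For $\xi\in\R$ put $F(\xi)=e^{-i\xi\rho}Fe^{i\xi\rho}$. It is norm continuous in $\xi$, because $F\in\cU$ and $\rho(\sigma)-\rho(\tau)$ is bounded when $D(\sigma,\tau)$ is. Moreover $[\lambda(g),F(\xi)]$ is compact. Indeed, $[\lambda(g),F]$ is compact and $\lambda(g)\rho\lambda(g)^{-1}=\rho+\beta_g$, with $\beta_g$ slowly varying.

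Let $\chi'_n$ be an $n$-cutoff for $S_n\Delta_n$. Then let $\chi_n$ be an $n$-cutoff for a finite set containing $\supp\chi'_n$. We take these sets so large that they exhaust $\Delta$ and that
\begin{equation}\label{comm}
\big\|[\lambda(g),(1-\chi_n)F(\xi)(1-\chi_n)]\big\|\le3/n\qquad\text{for }g\in S_n,\ |\xi|\le n^2 .
\end{equation}

\emph{First homotopy.} Put $F_{n,s}=(1-s\chi_n)F(1-s\chi_n)$ and $F_n=F_{n,1}$. These are odd self-adjoint contractions, with $1-F_{n,s}^2$ compact. Identifying $\cS$ with $C_0(-1,1)$ by an odd homeomorphism, we get graded homomorphisms $\psi\mapsto\psi(F_{n,s})$ into the compact operators.

The $\chi_n$ tend strongly to $1$ and asymptotically commute with $\lambda(g)$, hence with $\pi_t(g)$. So $F_{n,s}$ asymptotically commutes with $\pi_1(g)$, and $F_n$ asymptotically commutes with every $\pi_t(g)$. The convergence is uniform in $s$ and $t$. By $G_0$-invariance it is uniform on compact subsets of $G$. The cycle given by $(\pi_1,F_{n,0})$ is trivial. Moving first $s$ and then $t$, we see that it is homotopic to the cycle given by $(\lambda,F_n)$.

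\emph{Adding the variable $y$.} On $L^2(\R,\C^2)$ consider the harmonic oscillator
\[O=\begin{pmatrix}0&y-d/dy\\ y+d/dy&0\end{pmatrix},\]
and put $\omega_n(\psi)=\psi(O/n)$ for $\psi\in C_0(\R)$. The operator $O$ has compact resolvent and an even one-dimensional kernel. So $\psi(O/sn)$, $s\in[0,1]$, joins $\omega_n(\psi)$ to $\psi(0)$ times the projection onto that kernel. We use three standard properties.
\begin{itemize}
\item[(O1)] $\omega_n(\psi)$ asymptotically commutes with translations, uniformly over bounded sets of them. Indeed, translation by $r$ changes $O/n$ by an operator of norm $|r|/n$.
\item[(O2)] Up to an error tending to $0$ in norm, $\omega_n(\psi)$ is supported in $|y|\le n^2/2$, and likewise in frequencies $|\xi|\le n^2$. This follows from $O^2\ge y^2-d^2/dy^2-1$.
\item[(O3)] If $\hat\psi$ has compact support, then $\omega_n(\psi)$ has propagation $O(1/n)$ in $y$, by finite propagation speed.
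\end{itemize}
Let $\cH=\ell^2(\Delta)\ho L^2(\R,\C^2)$, with $G$ acting trivially on the second factor. Using $\nabla$, we find that a trivial cycle on $\cH$ is homotopic to $(\lambda\otimes1,\Theta^0)$. Here $\Theta^0$ is the composite of $\nabla$ with $\psi\ho\psi'\mapsto\psi(F_n)\ho\omega_n(\psi')$.

\emph{Second homotopy.} For $s\in[0,1]$, let $E_s$ be the unitary that translates the copy of $L^2(\R,\C^2)$ indexed by $\sigma$ by $s\rho(\sigma)$. Put $F_n^s=E_s(F_n\otimes1)E_s^{-1}$. Compact operators are killed asymptotically by $1-\chi_n$. So, up to an error that is arbitrarily small for large $n$, we may replace $F$ here by an odd operator $F'$ of finite propagation. Then $F_n^s$ becomes a sum of boundedly many weighted partial permutations of $\Delta$, accompanied by bounded translations in $y$. By (O1), its graded commutators with $\omega_n(\psi')$ tend to $0$, uniformly in $s$. Hence
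\[\psi\ho\psi'\mapsto\psi(F_n^s)\,(1\ho\omega_n(\psi'))\]
is a graded $*$-homomorphism into $C([0,1],\cK(\cH))_\infty$. Let $\Theta^s$ be its composite with $\nabla$.

After Fourier transform in $y$, the operator $F_n^s$ is multiplication by $(1-\chi_n)F(s\xi)(1-\chi_n)$. By \eqref{comm} and (O2), $\Theta^s$ asymptotically commutes with $\lambda\otimes1$. So $(\lambda\otimes1,\Theta^s)$ is a homotopy.

\emph{The last cycle is controlled.} Extend $\mu_n(\sigma,\cdot)$ to $\R$ by making it constant on each side of $[-n^2,n^2]$. Let $\upsilon_\sigma$ be the uniform measure on the vertices of $\sigma$. The $n$-th position is given by the level sets of positive measure of the map
\[(\sigma,y)\mapsto\chi'_n(\sigma)\,\upsilon_\sigma+(1-\chi_n'(\sigma))\,\mu_n(\sigma,y).\]
The number of atoms is bounded independently of $n$. By Proposition \ref{pos} a), $\lambda(g)\otimes1$ is $(g,O(1/n))$-controlled for $g\in S_n$.

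It remains to approximate $\psi(F_n^1)(1\ho\omega_n(\psi'))$, and we may assume that $\hat\psi'$ has compact support. By compactness and (O2), we may multiply it on the right by the characteristic function of $\Delta'_n\times[-n^2/2,n^2/2]$, for suitable finite sets $\Delta'_n$. Now approximate $\psi$ by a polynomial and $F$ by $F'$. The result is a bounded sequence of compact operators. Each is a sum of products of boundedly many operators of two kinds.

The first kind fixes $\sigma$ and moves $y$ by $O(1/n)$, by (O3). The second kind moves $(\sigma,y)$ to points $(\tau,y+\rho(\tau)-\rho(\sigma))$, with $D(\sigma,\tau)$ bounded and $\sigma,\tau\notin\supp\chi'_n$. For large $n$, the variable $y$ stays in $[-n^2,n^2]$ throughout. By Proposition \ref{pos} b), each move changes the position by $O(1/n)$. So $(\lambda\otimes1,\Theta^1)$ is controlled over $T$.
\end{proof}

This completes the proof of Theorem \ref{main}.

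\section*{Index of notation}
\noindent Section 1: $\cS$, $\nabla$, $E_\infty$, $\Prob_N$, $\Pi$, $\cQ$.\\
Section 3: $\angle_v$, $\pr_v$, $D$, $D_v$, $L$, $T$, $r^u_k$, $\nu$, $\Delta$, $\lambda$, $e_u$, $R_{u,t}$, $U_{u,t}$, $c_t$, $\partial^u$.\\
Section 4: $G_0$, $S_n$, $\langle Y\rangle$, $\Reg_k$, $\Cut_k$, $\zeta_\sigma$, $\rho$, $\eta_\sigma$, $\beta_g$, $\mu_n$.\\
Section 5: $\cU$, $F$, $\pi_t$, $\omega_n$.

\end{document}
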